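\documentclass[11pt,letterpaper]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\K}{\mathcal K}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Wr}{Wr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\supp}{supp}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\title{Amenable groups with two conjugacy classes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
There exists an infinite elementary amenable group in which all nontrivial elements are conjugate. Moreover, every countable amenable group that is residually rationally solvable embeds into an amenable group with this property. We obtain these results by finding a class of elementary amenable groups within which the equation $x^{-1}ax=b$ can be solved for all nontrivial $a$ and $b$. It also follows that the Baumslag--Gersten groups are residually amenable, which answers a question of Linton.
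\end{abstract}

\section{Introduction}

Let $a$ and $b$ be nontrivial elements of a torsion-free group $G$. The \emph{conjugacy equation}
\begin{equation}\label{Eq:conj}
x^{-1}ax=b
\end{equation}
is said to be \emph{solvable in} a class of groups if some overgroup of $G$ from this class contains a solution. Higman, Neumann, and Neumann \cite{HNN49} showed that (\ref{Eq:conj}) is always solvable in the class of torsion-free groups. By iterating their construction, they obtained the first infinite groups with exactly two conjugacy classes.

Infinite groups with finitely many conjugacy classes are now known to exist under various additional restrictions. Ivanov found finitely generated examples of large prime exponent (see \cite[Theorem 41.2]{Ol91}), Osin \cite{Os10} constructed finitely generated examples with two classes, and Minasyan \cite{Mi09} obtained such groups with property (T) and any prescribed countable outer automorphism group. Goldbring, Kunnawalkam Elayavalli, and Lodha \cite{GKL} proved that generic countable left-orderable and locally indicable groups have two conjugacy classes.

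These results rest on HNN extensions or on small cancellation theory, and neither method is suited to preserving amenability. For instance, an HNN extension with two proper associated subgroups contains a non-cyclic free subgroup. Infinite amenable groups can be simple, even when finitely generated \cite{JM13}. To the best of our knowledge, however, it has remained unknown whether an infinite amenable group can have finitely many conjugacy classes. We show that it can.

\begin{thm}\label{Thm:Two}
There exist $2^{\aleph_0}$ pairwise non-isomorphic countably infinite groups that are elementary amenable, locally indicable, and have exactly two conjugacy classes.
\end{thm}

We deduce this from an embedding theorem. A group is \emph{rationally solvable} if it has a finite normal series with torsion-free abelian factors. Torsion-free nilpotent groups and free solvable groups are examples.

\begin{thm}\label{Thm:Emb}
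Let $G$ be a nontrivial countable amenable group that is residually rationally solvable. Then $G$ embeds into a countable, locally indicable, amenable group with exactly two conjugacy classes. If $G$ is elementary amenable, the latter group can be chosen elementary amenable as well.
\end{thm}

The groups in Theorem \ref{Thm:Two} cannot be finitely generated, since a finitely generated simple elementary amenable group is finite \cite{Ch80}. We do not know whether an infinite finitely generated amenable group can have two conjugacy classes, or whether Theorem \ref{Thm:Emb}, without local indicability, extends to all countable torsion-free amenable groups.

Our starting point is the work of Buturlakin, Klyachko, and Osin \cite{BKO}. They call a class of groups \emph{simple} if any two of its members embed into a third one so that a given element of the first lies in the normal closure of a given nontrivial element of the second, and they use this property to solve equations without leaving the class. For torsion-free groups, they verify it by amalgamating the two elements. For amenable groups, where free amalgamation is unavailable, they use wreath products and the fact that the sequence $(\ldots,1,1,g,g,\ldots)$ differs from its shift in a single entry \cite[Proposition 2.2]{BKO}. (Step sequences of this kind already appear in \cite{NN59}.) We show that this device can be made strong enough to replace both cyclic amalgams and HNN extensions. The basic observation is that changing the last $b$ to $a$ in
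\begin{equation}\label{Eq:step}
(\ldots,b,b,b,a,a,a,\ldots)
\end{equation}
has the same effect as a shift. We apply it along a family of lines permuted by a group (Section \ref{Sec:Lift}), and to infinite tensor powers and product sets (Section \ref{Sec:Shift}). The class $\K$ defined in Section \ref{Sec:Class} is large enough to contain all the resulting groups, yet small enough to allow an inductive proof that (\ref{Eq:conj}) is solvable in it; see Theorem \ref{Thm:main}.

The same theorem has consequences for residual properties. Arzhantseva asked whether all one-relator groups are residually amenable \cite[Problem 18.6]{Kou}; the weaker statement that they are sofic was recently proved by Son \cite{So26}. Linton \cite[Section 1]{Li24} asked specifically about the Baumslag--Gersten groups
$$
BG(n)=\la a,t\mid a^{a^t}=a^n\ra,\qquad n\ne 0.
$$
Recall that every finite quotient of $BG(2)$ is cyclic \cite{Ba69}, and so is every solvable quotient. We answer Linton's question affirmatively.

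\begin{thm}\label{Thm:Res}
Suppose that $G$ is obtained from free groups and rationally solvable groups by finitely many amalgamated products and HNN extensions over cyclic subgroups. Then $G$ has a free normal subgroup with elementary amenable quotient, and $G$ is residually elementary amenable. In particular, this holds for every $BG(n)$.
\end{thm}

In what follows, groups act on the left and $x^y$ stands for $y^{-1}xy$. A function has \emph{finite range} if it takes finitely many values. The \emph{support} $\supp m$ of a group-valued function $m$ is the set where $m\ne1$. A group is \emph{locally indicable} if each of its nontrivial finitely generated subgroups maps onto $\ZZ$.

\section{A class of elementary amenable groups}\label{Sec:Class}

We first describe the two kinds of extensions from which, together with abelian ones, our groups are built.

For a group $A$ and a set $\Omega$, let $\Wr(A,\Omega)=A^\Omega\rtimes\Sym(\Omega)$ be the unrestricted wreath product. An element $g$ of this group is given by a permutation $\omega\mapsto g\omega$ of $\Omega$ and by \emph{labels} $g|_\omega\in A$, which multiply according to the rule
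$$
(gg')|_\omega=g|_{g'\omega}\; g'|_\omega .
$$
The base $A^\Omega$ consists of the elements acting trivially on $\Omega$. For $U\subseteq\Omega$ and $\alpha\in A$, we denote by $\iota_U(\alpha)$ the element of the base equal to $\alpha$ on $U$ and to $1$ elsewhere.

\begin{defn}
Let $G\le\Wr(A,\Omega)$. A set $U\subseteq\Omega$ is \emph{$G$-small} if every $g\in G$ has only finitely many distinct labels on $U$. The subgroup $G$ is \emph{tame} if every element of $G\cap A^\Omega$ has $G$-small support.

A normal subgroup $M$ of an abstract group $G$ is an \emph{$A$-layer} if $G$ can be identified with a tame subgroup of some $\Wr(A,\Omega)$ so that $M=G\cap A^\Omega$.
\end{defn}

Subsets and finite unions of $G$-small sets are $G$-small. So are their $G$-translates, because $g|_{g'\omega}=(gg')|_\omega\,(g'|_\omega)^{-1}$. Note also that the elements of a layer are functions of finite range.

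\begin{lem}\label{Lem:Sat}
Let $G\le\Wr(A,\Omega)$ be tame, let $A\le A'$, and let $S(A')$ be the group of all finite range functions $\Omega\to A'$ with $G$-small support. Then $S(A')G$ is a tame subgroup of $\Wr(A',\Omega)$. It has the same small sets and the same image in $\Sym(\Omega)$ as $G$.
\end{lem}

\begin{proof}
For $g\in G$ and $m\in S(A')$, we have $(gmg^{-1})|_{g\omega}=g|_\omega\, m|_\omega\,(g|_\omega)^{-1}$. Hence $G$ normalizes $S(A')$. Multiplication by a finite range function does not affect whether the number of labels on a set is finite, so the small sets are unchanged. Finally, $G\cap A^\Omega\le S(A')$, and therefore $S(A')G$ meets the base in $S(A')$.
\end{proof}

If a subgroup $W$ of a group $P$ acts on a group $A$ by automorphisms, we denote by $\Ind_W^PA$ the induced $P$-group. This is the restricted direct product of copies of $A$ indexed by $P/W$ and permuted by $P$, where $W$ acts on the copy $A$ indexed by the trivial coset in the given way. We will use the natural inclusion
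\begin{equation}\label{Eq:ind}
(\Ind_{W\cap P_1}^{P_1}A)\rtimes P_1\;\le\;(\Ind_W^PA)\rtimes P
\qquad\text{for } P_1\le P.
\end{equation}

\begin{lem}\label{Lem:Ex}
In each of the following cases, $M$ is an $A$-layer of $M\rtimes P$.
\begin{enumerate}
\item[(a)] $M$ is the group of all finite range functions from a $P$-set $Y$ to $A$.
\item[(b)] $M=\Ind_W^PA$, where $W$ acts on $A$ by conjugation through a homomorphism $\theta\colon W\to A$.
\end{enumerate}
\end{lem}

\begin{proof}
In case (a), let $\Omega=Y\sqcup P$, let $P$ act on $\Omega$ with trivial labels, and extend the functions from $M$ by $1$. All subsets of $\Omega$ are then small. In case (b), let $Y=P/W$ and again $\Omega=Y\sqcup P$. Choose coset representatives $t_y$, $y\in Y$, and give $p\in P$ the label $\theta(t_{py}^{-1}pt_y)$ at $y\in Y$ and trivial labels elsewhere. Then $M$ is identified with the group of finitely supported functions $Y\to A$, and finite sets are small. In both cases, $P$ acts faithfully on $\Omega$, so $M$ is the intersection of $M\rtimes P$ with the base.
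\end{proof}

The second kind of extension is modelled on Hall's wreath powers \cite{Ha62}.

\begin{defn}\label{Def:Stack}
A group $G=K\rtimes H$ is an \emph{$A$-stack over $H$} if there are a totally ordered set $I$ with a transitive order-preserving action of $H$, a point $o\in I$, and subgroups $M_i\le K$, $i\in I$, called \emph{levels}, such that the following hold.
\begin{enumerate}
\item[(a)] $hM_ih^{-1}=M_{hi}$ for $h\in H$, and $M_j$ normalizes $M_i$ whenever $j>i$.
\item[(b)] Every element of $K$ has a unique \emph{normal form} $m_1\cdots m_k$, where $k\ge0$, $m_r\in M_{i_r}\setminus\{1\}$, and $i_1>\dots>i_k$.
\item[(c)] Let $K_{>i}=\la M_j\mid j>i\ra$, let $H_o$ be the stabilizer of $o$, and let $P=K_{>o}\rtimes H_o$. Then $M_o$ is an $A$-layer of the subgroup $M_o\rtimes P$ of $G$.
\end{enumerate}
\end{defn}

\begin{defn}\label{Def:K}
Let $\K$ be the smallest class of groups that contains the trivial group, is closed under isomorphisms and subgroups, and satisfies the following conditions.
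\begin{enumerate}
\item[(K1)] If $M\lhd G$ is torsion-free abelian and $G/M\in\K$, then $G\in\K$.
\item[(K2)] If $M$ is an $A$-layer of $G$ and $A,\,G/M\in\K$, then $G\in\K$.
\item[(K3)] If $G$ is an $A$-stack over $H$ and $A,H\in\K$, then $G\in\K$.
\end{enumerate}
\end{defn}

\begin{prop}\label{Prop:K}
Every group in $\K$ is elementary amenable and locally indicable. The class $\K$ contains all rationally solvable groups and is closed under finite direct products and restricted wreath products.
\end{prop}

\begin{proof}
Elementary amenability and local indicability are preserved by subgroups, extensions, and directed unions. A finitely generated subgroup of an $A$-layer consists of functions that are constant on the parts of one finite partition of $\Omega$, so it embeds into a finite direct power of $A$. In a stack, $K$ is the directed union of the subgroups generated by finitely many levels, and each of these is an iterated extension of copies of $M_o$. This proves the first claim. The others follow from (K1), and from (K2) together with Lemma \ref{Lem:Ex}.
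\end{proof}

We will need one concrete family of stacks. Let $Q\le\Sym(Y)$, and let $H$ act transitively on a totally ordered set $I$ preserving the order. Then $H$ acts on $Y^I$ by $(hx)_{hi}=x_i$. For $x\in Y^I$, write $x_{>i}=(x_j)_{j>i}$. Let $M_i$ be the group of all permutations of $Y^I$ that change only the $i$th coordinate and do so by a rule
$$
x_i\mapsto\mu(x_{>i})\,x_i,
$$
where $\mu$ is a finite range function with values in $Q$. Set $T(Q,I)=\la M_i\mid i\in I\ra$.

\begin{lem}\label{Lem:Tri}
If $Q,H\in\K$, then $T(Q,I)\rtimes H\in\K$.
\end{lem}

\begin{proof}
We check that this group is a $Q$-stack over $H$. Conjugation by an element of $M_j$, $j>i$, or of the stabilizer $H_i$ merely precomposes $\mu$ with a permutation of its domain. This gives condition (a) and the existence of normal forms. A product $m_1\cdots m_k$ in normal form acts on the coordinates with indices at least $i_1$ exactly as $m_1$ does. Thus it determines $i_1$ and $m_1$, and uniqueness follows by induction. Condition (c) holds by Lemma \ref{Lem:Ex}(a).
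\end{proof}

\section{Lifting solutions from a quotient}\label{Sec:Lift}

In this section, we solve (\ref{Eq:conj}) when $a$ and $b$ have the same nontrivial image in a group from $\K$.

\begin{prop}\label{Prop:Lift}
Let $E$ be any group, let $\pi\colon E\to H$ be a homomorphism with $H\in\K$, and let $a,b\in E$ satisfy $\pi(a)=\pi(b)\ne1$. Then $E$ has an overgroup $E'$ such that
\begin{enumerate}
\item[(a)] $a$ and $b$ are conjugate in $E'$, and $\pi$ extends to a homomorphism $E'\to H$;
\item[(b)] $E'$ has an $E$-layer with quotient in $\K$; in particular, if $E$ is amenable, is elementary amenable, or belongs to $\K$, then the same is true of $E'$;
\item[(c)] if $E$ is residually $\K$, then so is $E'$.
\end{enumerate}
\end{prop}

The proof uses the following classical facts.

\begin{thm*}[Brodskii \cite{Br84}, Conrad \cite{Co59}; see also \cite{RR02}]
Every locally indicable group admits a Conradian left order. For such an order and any $h\ne1$, the smallest convex subgroup containing $h$ admits a homomorphism to $\RR$ that does not vanish at $h$.
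\end{thm*}

\begin{proof}[Proof of Proposition \ref{Prop:Lift}]
Let $h=\pi(a)$. Since $H$ is locally indicable, there are a left order on $H$, a convex subgroup $C\ni h$, and a homomorphism $\varphi\colon C\to\RR$ with $\varphi(h)=1$. By convexity, the set $I=H/C$ inherits an $H$-invariant total order. Let $o$ be the trivial coset and choose coset representatives $t_i$, $i\in I$, with $t_o=1$. Using representatives of the right cosets of $C$, we also choose a function $\psi\colon H\to\RR$ such that $\psi(cy)=\varphi(c)+\psi(y)$ for all $c\in C$ and $y\in H$.

Let $\Omega=\ZZ^I\times H$, with $H$ acting by $g(x,y)=(gx,gy)$. We call $\Omega_x=\{x\}\times H$ the \emph{fiber} over $x$. Let $e_i\in\ZZ^I$ be the indicator of $i$, and define $f_i\in\Sym(\Omega)$ by
$$
f_i(x,y)=\begin{cases}(x+e_i,\,y)&\text{if $x_j=0$ for all $j>i$,}\\ (x,y)&\text{otherwise.}\end{cases}
$$
Then $gf_ig^{-1}=f_{gi}$ in $\Sym(\Omega)$. The group $\Phi=\la f_i\mid i\in I\ra$ is a subgroup of $T(\ZZ,I)$, where $\ZZ$ acts on itself by translations. Since $\Phi$ does not move the second coordinate, $\Phi$ and $H$ generate a copy of $\Phi\rtimes H$ in $\Sym(\Omega)$. This group belongs to $\K$ by Lemma \ref{Lem:Tri}.

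We regard $\Phi$ as a subgroup of $\Wr(E,\Omega)$ with trivial labels, and we equip $H$ with labels as follows. If the set $\{j\mid x_j\ne0\}$ has a least element $i$, we say that $x$ has \emph{type} $(i,+)$ or $(i,-)$ according to the sign of $x_i$. Otherwise, in particular for $x=0$, we say that $x$ has type $0$. Define $\lambda\in E^\Omega$ by
$$
\lambda(x,y)=\begin{cases}
a^{\lfloor\psi(t_i^{-1}y)\rfloor}&\text{if $x$ has type $(i,+)$,}\\
b^{\lfloor\psi(t_i^{-1}y)\rfloor}&\text{if $x$ has type $(i,-)$,}\\
1&\text{if $x$ has type $0$.}
\end{cases}
$$
For $g\in H$, let $\tilde g=\lambda g\lambda^{-1}\in\Wr(E,\Omega)$, so that $\tilde g|_\omega=\lambda(g\omega)\lambda(\omega)^{-1}$. These elements form a subgroup $\widetilde H\cong H$. If $x$ has type $(i,+)$, then $gx$ has type $(gi,+)$. Writing $gt_i=t_{gi}c$ with $c\in C$, we obtain
\begin{equation}\label{Eq:label}
\tilde g|_{(x,y)}=a^{\lfloor s+\varphi(c)\rfloor-\lfloor s\rfloor},\qquad\text{where } s=\psi(t_i^{-1}y).
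\end{equation}
The same formula with $b$ in place of $a$ holds for type $(i,-)$, and the label is trivial for type $0$. Thus $\tilde g$ has at most two distinct labels on each fiber, and $\tilde g|_{(x,y)}$ depends on $x$ only through its type.

The permutation $f_i$ preserves the type of $x$ unless $x\in\{0,-e_i\}$. Indeed, if $x$ has a nonzero coordinate above $i$, then $x$ is not moved. If $x$ has a nonzero coordinate below $i$, then its type is determined by the coordinates below $i$. In the remaining case $x\in\ZZ e_i$, and the claim is clear. Consequently,
\begin{equation}\label{Eq:almost}
\tilde g|_{f_i\omega}=\tilde g|_\omega\qquad\text{for all }\omega\notin\Omega_0\cup\Omega_{-e_i}.
\end{equation}

Let $S\le E^\Omega$ be the group of finite range functions supported on finitely many fibers. It is normalized by $\Phi$ and by $\widetilde H$. The label of $\tilde gf_i\tilde g^{-1}$ at $g\omega$ is $\tilde g|_{f_i\omega}(\tilde g|_\omega)^{-1}$, so (\ref{Eq:almost}) gives $\tilde gf_i\tilde g^{-1}\in Sf_{gi}$. It follows that
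$$
E'=S\,\Phi\,\widetilde H
$$
is a subgroup of $\Wr(E,\Omega)$ with $E'\cap E^\Omega=S$ and $E'/S\cong\Phi\rtimes H$. Every fiber is $E'$-small, so $S$ is an $E$-layer. This proves (b), since finitely generated subgroups of $S$ embed into finite powers of $E$.

The group $\widetilde H$ preserves $\Omega_0$ and has trivial labels there, so it centralizes $\iota_{\Omega_0}(E)$. Therefore,
$$
\e(u)=\iota_{\Omega_0}(u)\,\widetilde{\pi(u)}
$$
defines an embedding $\e\colon E\to E'$. Its composition with the natural map $E'\to\Phi\rtimes H\to H$ is $\pi$.

Both $\e(a)$ and $\e(b)$ induce the permutation $h$ of $\Omega$, which commutes with $f_o$ because $ho=o$. On the fibers over $x\notin\ZZ e_o$, both have the same labels as $\tilde h$, and these labels are invariant under $f_o$ by (\ref{Eq:almost}). On the fiber over $ke_o$, formula (\ref{Eq:label}) with $c=h$ and the definition of $\e$ show that the labels are constant and given by the table
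$$
\begin{array}{c|ccc}
 & k<0 & k=0 & k>0\\ \hline
\e(a) & b & a & a\\
\e(b) & b & b & a
\end{array}
$$
The label of $f_o^{-1}\e(b)f_o$ at $\omega$ is $\e(b)|_{f_o\omega}$. Hence $f_o^{-1}\e(b)f_o=\e(a)$, which proves (a).

Finally, a homomorphism $E\to Q$ with $Q\in\K$ induces a homomorphism $E'\to\Wr(Q,\Omega)$. Its image meets $Q^\Omega$ in the image of $S$. It is therefore tame and belongs to $\K$ by (K2). If $E$ is residually $\K$, these homomorphisms separate the elements of $E'$, and (c) follows.
\end{proof}

\begin{cor}\label{Cor:Sep}
Let $A,H\in\K$, and let $F$ be a finite set of elements $(g,h)\in A\times H$ with $h\ne1$. Then $A\times H$ has an overgroup $N\rtimes H\in\K$ with $A\le N$ in which every $(g,h)\in F$ is conjugate to $(1,h)$.
\end{cor}

\begin{proof}
Apply Proposition \ref{Prop:Lift} once for each element of $F$, starting from the projection $A\times H\to H$ and using its extension at each subsequent step. The final extension is a retraction onto $H$. Let $N$ be its kernel.
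\end{proof}

\section{Conjugating by shifts}\label{Sec:Shift}

We now treat three situations not covered by Proposition \ref{Prop:Lift}. In the first, the sequence (\ref{Eq:step}) is read as an infinite tensor.

Suppose that $M\lhd G$ is torsion-free abelian and $Q=G/M$. By the Kaloujnine--Krasner theorem \cite{KK51}, $G$ embeds into the unrestricted wreath product $M^Q\rtimes Q$ so that $M$ goes into the base. Setting $V=(M\otimes\QQ)^Q$, we obtain
\begin{equation}\label{Eq:KK}
G\le V\rtimes Q,\qquad M\le V,
\end{equation}
where $V$ is a rational vector space with a linear action of $Q$.

\begin{lem}\label{Lem:Tensor}
Let $V$ be a rational vector space with a linear action of $Q\in\K$, and let $F\subseteq V\setminus\{0\}$ be finite. Then $V\rtimes Q$ embeds into a group $V'\rtimes Q'$ of the same kind so that $V\le V'$ and the elements of $F$ become pairwise conjugate.
\end{lem}

\begin{proof}
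By induction, it suffices to consider $F=\{a,b\}$. Let $V'$ be the direct limit of the spaces $\bigotimes_{j=-n}^{n}V$ under the injective maps $x\mapsto b\otimes x\otimes a$. The restricted wreath product $Q'=Q\wr\ZZ\in\K$ acts on $V'$: the $j$th copy of $Q$ acts on the $j$th tensor factor, and $\ZZ$ shifts the factors. Identify $Q$ with the copy indexed by $0$, and send $x\in V$ to
$$
\cdots\otimes b\otimes b\otimes x\otimes a\otimes a\otimes\cdots,
$$
where $x$ is in position $0$. This embeds $V\rtimes Q$ into $V'\rtimes Q'$, and the images of $a$ and $b$ differ by a shift.
\end{proof}

In the second situation, (\ref{Eq:step}) is read as an infinite product of sets.

\begin{lem}\label{Lem:Sets}
Let $A\in\K$, and let $G\le\Wr(A,\Omega)$ be a tame subgroup whose image $Q$ in $\Sym(\Omega)$ belongs to $\K$. Let $U_1,\dots,U_k$ be nonempty $G$-small sets. Then $S(A)G$ has an overgroup in $\K$ in which $\iota_{U_1}(\alpha),\dots,\iota_{U_k}(\alpha)$ are pairwise conjugate for every $\alpha\in A$.
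\end{lem}

\begin{proof}
By Lemma \ref{Lem:Sat}, we can assume that $G=S(A)G$. We use induction on $k$. There is nothing to prove if $k\le1$ or $|\Omega|=1$, so we exclude these cases.

Let $X=\Omega^\ZZ$. For $j\in\ZZ$ and $g\in G$, define $\rho_j(g)\in\Wr(A,X)$ by the following two rules.
\begin{itemize}
\item If $x_i\in U_2$ for all $i>j$, then $\rho_j(g)$ replaces the coordinate $x_j$ of $x$ with $gx_j$. Otherwise it fixes $x$.
\item If $x_i\in U_2$ for all $i>j$ and $x_i\in U_1$ for all $i<j$, then $\rho_j(g)|_x=g|_{x_j}$. Otherwise the label is trivial.
\end{itemize}
Neither condition involves $x_j$, and both can be satisfied. Hence each $\rho_j$ is an injective homomorphism. Let $t$ be the shift of $X$, with trivial labels, for which $t\rho_j(g)t^{-1}=\rho_{j+1}(g)$, and let $G'=\la\rho_0(G),t\ra$. Directly from the definition,
\begin{equation}\label{Eq:sets}
\rho_0(\iota_{U_1}(\alpha))=\rho_1(\iota_{U_2}(\alpha))=t\,\rho_0(\iota_{U_2}(\alpha))\,t^{-1}.
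\end{equation}

Each element of $T(Q,\ZZ)$ changes only finitely many coordinates, so $T(Q,\ZZ)\rtimes\ZZ$ acts faithfully on $X$. This group contains the image of $G'$ in $\Sym(X)$, which therefore belongs to $\K$ by Lemma \ref{Lem:Tri}.

We next show that $G'$ is tame. By a \emph{box} we mean a product $\prod_{i\in\ZZ}R_i$ of $G$-small sets with $R_i=U_2$ and $R_{-i}=U_1$ for all sufficiently large $i$. Each of the elements $t^{\pm1}$ and $\rho_j(g)$ maps every box into a box and has finitely many labels on it. Thus boxes are $G'$-small, and it suffices to show that every $w\in G'\cap A^X$ is supported in a box.

Since $w$ acts trivially on $X$, it can be written as
$$
w=\rho_{j_\ell}(g_\ell)\cdots\rho_{j_1}(g_1),\qquad |j_1|,\dots,|j_\ell|\le n.
$$
Let $\Sigma$ be the finite set of all products $g_{r_s}\cdots g_{r_1}$ with $s\ge0$ and $r_1<\dots<r_s$. The set
$$
R=\bigcup_{\sigma\in\Sigma}\sigma^{-1}(U_1\cup U_2)\;\cup\bigcup_{\sigma\in\Sigma\cap A^\Omega}\supp\sigma
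$$
is $G$-small because $G$ is tame. Suppose that $w|_x\ne1$, and apply the letters of $w$ to $x$ one at a time. At each moment, the $i$th coordinate of the current point lies in $\Sigma x_i$. Some letter, of index $j$ say, contributes a nontrivial label. At that moment the coordinates above $j$ lie in $U_2$ and those below $j$ lie in $U_1$. It follows that $x_i\in U_2$ for $i>n$, that $x_i\in U_1$ for $i<-n$, and that $x_i\in R$ for all $i\ne j$.

Assume that $x_j\notin R$. Then the $j$th coordinate never enters $U_1\cup U_2$. Hence all letters of index different from $j$ contribute trivial labels, and the letters of index less than $j$ do not move the point. In particular, the coordinates below $j$ lie in $U_1$ at all times. We conclude that $w|_x=\sigma|_{x_j}$, where $\sigma\in\Sigma$ is the product of those $g_r$ with $j_r=j$ that are applied while all coordinates above $j$ lie in $U_2$. The evolution of the coordinates above $j$ depends only on $x_{>j}$. Therefore, $w$ acts as $\sigma$ on the $j$th coordinate of every $x'\in X$ with $x'_{>j}=x_{>j}$. As $w$ acts trivially on $X$, we get $\sigma\in A^\Omega$. But then $x_j\in\supp\sigma\subseteq R$, a contradiction. Thus $\supp w$ lies in the box with $R_i=R$ for $|i|\le n$, $R_i=U_2$ for $i>n$, and $R_i=U_1$ for $i<-n$.

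Finally, $\rho_0(\iota_{U_r}(\alpha))=\iota_{U_r'}(\alpha)$, where $U_r'$ is the nonempty box
$$
\cdots\times U_1\times U_1\times U_r\times U_2\times U_2\times\cdots
$$
with $U_r$ in position $0$. In view of (\ref{Eq:sets}), it remains to apply the inductive hypothesis to $G'$ and $U_2',\dots,U_k'$.
\end{proof}

The third construction conjugates a retract into the kernel of the retraction.

\begin{lem}\label{Lem:Retract}
Let $E=N\rtimes H\in\K$, and let $\theta\colon H\to N$ be an embedding. Then $E$ has an overgroup in $\K$ in which $h$ is conjugate to $\theta(h)$ for every $h\in H$.
\end{lem}

\begin{proof}
Take copies $E_i$, $i\in\ZZ$, of $E$, and write $u_i$ for the copy of $u\in E$ in $E_i$. Let $W_i\le E_{i+1}$ be the copy of $\theta(H)$. We let $\theta(h)_{i+1}\in W_i$ act on $E_i$ as conjugation by $h_i$. For $m\le n$, define groups $L_{m,n}$ by
$$
L_{n,n}=E_n,\qquad L_{m,n}=\big(\Ind_{W_m}^{L_{m+1,n}}E_m\big)\rtimes L_{m+1,n}\quad(m<n).
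$$
The group $L_{m,n}$ is generated by its subgroups $E_m,\dots,E_n$. It is contained in $L_{m-1,n}$ by definition, and in $L_{m,n+1}$ by (\ref{Eq:ind}) and downward induction on $m$. All these inclusions are the identity on the groups $E_i$. Let $K$ be the union of the groups $L_{m,n}$. The shift $u_i\mapsto u_{i+1}$ defines an action of $\ZZ$ on $K$.

The subgroups $M_i=\Ind_{W_i}^{K_{>i}}E_i$, where $K_{>i}=\la E_j\mid j>i\ra$, satisfy conditions (a) and (b) of Definition \ref{Def:Stack} by construction. They satisfy (c), with $A=E$, by Lemma \ref{Lem:Ex}(b). Hence $K\rtimes\ZZ\in\K$. The map $uh\mapsto u_0\,\theta(h)_1$, where $u\in N$ and $h\in H$, embeds $E$ into $E_0\rtimes W_0\le K$. It sends $h$ to $\theta(h)_1$ and $\theta(h)$ to $\theta(h)_0$, and these elements are conjugate by the shift.
\end{proof}

\section{Reducing a stack to one level}\label{Sec:Stack}

Throughout this section, $G=K\rtimes H$ is an $A$-stack with $A,H\in\K$, and we keep the notation of Definition \ref{Def:Stack}. Note that $P$ and $M_o\rtimes P$ belong to $\K$, being subgroups of $G$. The following result reduces questions about elements of $K$ to questions about elements of the layer $M_o$.

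\begin{prop}\label{Prop:Stack}
For every finite $F\subseteq K\setminus\{1\}$, there is a finite $F^*\subseteq M_o\setminus\{1\}$ with the following property. For any overgroup $A'\in\K$ of $M_o\rtimes P$, there exist an overgroup $G'\in\K$ of $G$ and an embedding $A'\to G'$ that is the identity on $M_o$, such that every element of $F$ is conjugate in $G'$ to an element of $F^*$.
\end{prop}

The main step is to enlarge all levels simultaneously.

\begin{lem}\label{Lem:Replace}
Let $A'\in\K$ be an overgroup of $M_o\rtimes P$. Then $G$ is contained in an $A'$-stack $G'=K'\rtimes H$ with the same set $I$ and with levels $M_i'\ge M_i$, such that the following hold.
\begin{enumerate}
\item[(a)] There is an embedding $A'\to M_o'$ that is the identity on $M_o$ and commutes with conjugation by elements of $P$.
\item[(b)] If $p\in P$, $m\in M_o$, and $pm$ is conjugate to $p$ in $A'$, then $pm$ is conjugate to $p$ in $G'$.
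\end{enumerate}
\end{lem}

\begin{proof}
Let $P$ act on $A'$ by conjugation. Let $A_i$, $i\in I$, be the direct factors of $\Ind_{H_o}^HA'$, with $A_o=A'$. The inclusion $M_o\le A_o$ and the action of $K_{>o}$ on $A_o$ are $H_o$-equivariant. Transporting them by $H$, we obtain, for every $i$, a well-defined inclusion $M_i\le A_i$ and an action of $K_{>i}$ on $A_i$ that extends its action on $M_i$.

For a finite set $J\subseteq I$, let $K_J=\la M_j\mid j\in J\ra$. We recursively define a group $L_J$ that contains $K_J$ and is generated by the groups $A_j$, $j\in J$. Let $L_\emptyset=\{1\}$. If $j=\min J$ and $J^-=J\setminus\{j\}$, let
\begin{equation}\label{Eq:LJ}
L_J=\big(\Ind_{K_{J^-}}^{L_{J^-}}A_j\big)\rtimes L_{J^-}\;\ge\;A_j\rtimes K_{J^-}\;\ge\;M_j\rtimes K_{J^-}=K_J.
\end{equation}

We claim that, for finite sets $J\subseteq D\subseteq I$, the identity maps of the groups $A_j$ extend to an embedding $L_J\to L_D$, and that $L_J\cap K_D=K_J$. We argue by induction on $|D|$. Let $j=\min D$. If $j\notin J$, then $J\subseteq D^-$, and the claim follows from the inductive hypothesis and the equality $L_{D^-}\cap K_D=K_{D^-}$. If $j\in J$, the inductive hypothesis gives $L_{J^-}\le L_{D^-}$ and $L_{J^-}\cap K_{D^-}=K_{J^-}$. Then (\ref{Eq:ind}) provides the embedding, and
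$$
L_J\cap K_D=M_j\rtimes(L_{J^-}\cap K_{D^-})=K_J.
$$

Let $K'$ be the directed union of the groups $L_J$. It contains $K$. Every $h\in H$ induces compatible isomorphisms $L_J\to L_{hJ}$, so the action of $H$ on $K$ extends to $K'$. Set $G'=K'\rtimes H$ and $K'_{>i}=\la A_j\mid j>i\ra$. Let $M_i'$ be the union of the induced groups in (\ref{Eq:LJ}) over all $J$ with $\min J=i$. Thus
$$
M_i'=\Ind_{K_{>i}}^{K'_{>i}}A_i.
$$
These subgroups are permuted by $H$, and $K'_{>i}$ normalizes $M_i'$. Existence and uniqueness of normal forms can be checked in a sufficiently large $L_J$, where they follow from (\ref{Eq:LJ}). The group $P'=K'_{>o}\rtimes H_o$ permutes the direct factors of $M_o'$ transitively, and the stabilizer of the factor $A_o$ is $K_{>o}\rtimes H_o=P$. Hence $M_o'=\Ind_P^{P'}A'$, and $G'$ is an $A'$-stack by Lemma \ref{Lem:Ex}(b).

The inclusion of $A'=A_o$ in $M_o'$, which we denote by $f\mapsto\hat f$, satisfies (a). If $f^{-1}pf=pm$ in $A'$, then $(p^{-1}f^{-1}p)f=m$. By (a), we have $(p^{-1}\hat f^{-1}p)\hat f=m$ in $G'$, that is, $\hat f^{-1}p\hat f=pm$. This proves (b).
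\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop:Stack}]
For each $g\in F$, take the first factor of its normal form and conjugate it into $M_o$ by an element of $H$. Let $F^*$ be the resulting set. Given $A'$, we first apply Lemma \ref{Lem:Replace} to obtain the required embedding of $A'$.

Enlargements provided by Lemma \ref{Lem:Replace} are again stacks in $\K$, and they preserve normal forms. It therefore suffices to show that an element of a stack with normal form $m_1\cdots m_k$, $k\ge2$, becomes conjugate to $p=m_1\cdots m_{k-1}$ after one such enlargement. Conjugating by an element of $H$, we can assume that $m_k\in M_o$, so that $p\in P\setminus\{1\}$; here $M_o$ and $P$ refer to the current stack. Proposition \ref{Prop:Lift}, applied to the projection $M_o\rtimes P\to P$, gives an overgroup $A''\in\K$ of $M_o\rtimes P$ in which $pm_k$ and $p$ are conjugate. Now apply Lemma \ref{Lem:Replace}(b) to $A''$.
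\end{proof}

\section{Solving the conjugacy equation}\label{Sec:Main}

We can now prove the result from which the theorems of the introduction will be derived.

\begin{thm}\label{Thm:main}
For every $G\in\K$ and every finite $F\subseteq G\setminus\{1\}$, there is an overgroup $G'\in\K$ of $G$ in which the elements of $F$ are pairwise conjugate.
\end{thm}

We first establish an amalgamation property. It shows, in particular, that $\K$ is a simple class in the sense of \cite{BKO}.

\begin{prop}\label{Prop:Amalg}
Let $G,B\in\K$, let $F\subseteq G\setminus\{1\}$ be finite, and let $v\in B\setminus\{1\}$. Then $G$ has an overgroup $G'\in\K$ such that every element of $F$ is the image of $v$ under some embedding $B\to G'$.
\end{prop}

Both statements are obvious for the trivial group and pass from $G$ to its subgroups, so we prove them by induction on the construction of $G$ in Definition \ref{Def:K}. In an inductive step, $G$ comes with an epimorphism $\pi\colon G\to H$, where $H=G/M$ in (K1) and (K2). The statement is assumed for $H$ and, in (K2) and (K3), also for $A$. We write
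$$
F_0=F\cap\ker\pi,\qquad F_1=F\setminus F_0.
$$

\begin{proof}[Proof of Proposition \ref{Prop:Amalg}]
We first reduce the inductive step to the case $F=F_0$. Suppose that $G_1\ge G$ is a suitable overgroup for $F_0$. By induction, there is a suitable overgroup $H'\ge H$ for $\pi(F_1)$. Embed $G$ into $G_1\times H'$ by $g\mapsto(g,\pi(g))$. The elements of $F_0$ go into the factor $G_1$. By Corollary \ref{Cor:Sep}, in a further overgroup from $\K$, each $g\in F_1$ is conjugate to $(1,\pi(g))$. This overgroup is suitable for $F$. From now on, we assume that $F=F_0\ne\emptyset$.

\emph{Case} (K2). Realize $G$ as a tame subgroup of $\Wr(A,\Omega)$. The functions in $F$ take finitely many nontrivial values $\alpha$. By induction, there is an overgroup $A'\in\K$ of $A$ with embeddings $\theta_\alpha\colon B\to A'$ such that $\theta_\alpha(v)=\alpha$. The group $S(A')G$ belongs to $\K$ by Lemma \ref{Lem:Sat}. Given $m\in F$, send $u\in B$ to the function equal to $\theta_{m(\omega)}(u)$ at $\omega\in\supp m$ and to $1$ elsewhere. This is an embedding $B\to S(A')$ taking $v$ to $m$. Note that this argument uses the inductive hypothesis only for $A$.

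\emph{Case} (K3). Let $F^*$ be given by Proposition \ref{Prop:Stack}. Apply the previous argument to the $A$-layer $M_o$ of $M_o\rtimes P$ and the set $F^*$, and then apply Proposition \ref{Prop:Stack} to the resulting overgroup.

\emph{Case} (K1). We call the pair $(B,v)$ \emph{abelian} if $v$ lies in a torsion-free abelian normal subgroup of $B$ with quotient in $\K$. Suppose first that this is so. By (\ref{Eq:KK}), we can assume that $G=V\rtimes H$ and $B=V_1\rtimes H_1$, where $V$ and $V_1$ are rational vector spaces, $H_1\in\K$, $F\subseteq V$, and $v\in V_1$. Let
$$
G'=(V\otimes V_1)\rtimes(H\times H_1)\in\K.
$$
The map $x\mapsto x\otimes v$ and the identity of $H$ embed $G$ into $G'$. For $m\in F$, the map $y\mapsto m\otimes y$ and the identity of $H_1$ embed $B$ into $G'$ and take $v$ to the image of $m$.

The pair $(B,v)$ does not change in any of the steps above. Hence the induction is complete for abelian pairs: the proposition holds for all $G\in\K$ whenever $(B,v)$ is abelian.

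We now run the induction again for an arbitrary pair $(B,v)$. Only case (K1) needs a new argument. By (\ref{Eq:KK}) and Lemma \ref{Lem:Tensor}, $G$ has an overgroup $G_1\in\K$ in which all elements of $F$ are conjugate to an element $m$ such that $(G_1,m)$ is abelian. Apply the case already proved to the group $B$, the set $\{v\}$, and the pair $(G_1,m)$. We obtain a group in $\K$ that contains copies of $B$ and $G_1$ with $v=m$. This group is as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:main}]
We first find an overgroup $G_1\in\K$ of $G$ in which the elements of $F_0$ are pairwise conjugate.

In case (K1), it is provided by (\ref{Eq:KK}) and Lemma \ref{Lem:Tensor}.

In case (K2), the inductive hypothesis gives an overgroup $A'\in\K$ of $A$ in which all nontrivial values of the functions from $F_0$ are conjugate to a single element $\alpha$. Choosing one conjugating element for each value, we see that every $m\in F_0$ is conjugate to $\iota_{\supp m}(\alpha)$ in $S(A')$. It remains to apply Lemma \ref{Lem:Sets} to $G\le\Wr(A',\Omega)$ and the sets $\supp m$, $m\in F_0$.

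This argument again uses the inductive hypothesis only for $A$. In case (K3), we can therefore apply it to $M_o\rtimes P$ and $F_0^*$, and then use Proposition \ref{Prop:Stack}.

If $F_1$ is empty, we are done. Otherwise, by induction, $H$ has an overgroup $H'\in\K$ in which all elements of $\pi(F_1)$ are conjugate to some $h\ne1$. If $F_0\ne\emptyset$, we use Proposition \ref{Prop:Amalg} to enlarge $G_1$ so that there is an embedding $\theta\colon H'\to G_1$ with $\theta(h)\in F_0$.

Embed $G$ into $G_1\times H'$ by $g\mapsto(g,\pi(g))$. Corollary \ref{Cor:Sep} gives an overgroup $N\rtimes H'\in\K$ of $G_1\times H'$, with $G_1\le N$, in which all elements of $F_1$ are conjugate to $h\in H'$. This finishes the proof if $F_0=\emptyset$. Otherwise, all elements of $F_0$ are conjugate to $\theta(h)$, and $\theta(H')\le N$. By Lemma \ref{Lem:Retract}, $h$ and $\theta(h)$ are conjugate in a further overgroup from $\K$.
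\end{proof}

\section{Applications}\label{Sec:App}

Since rationally solvable groups belong to $\K$, Theorem \ref{Thm:Emb} is a special case of the following.

\begin{thm}\label{Thm:EmbK}
Every nontrivial countable amenable group $G$ that is residually $\K$ embeds into a countable, locally indicable, amenable group with exactly two conjugacy classes. If $G$ is elementary amenable, the latter group can be chosen elementary amenable.
\end{thm}

\begin{proof}
Let $\mathcal R$ be the class of countable amenable (respectively, elementary amenable) groups that are residually $\K$. We show that (\ref{Eq:conj}) is solvable in $\mathcal R$ for any $G\in\mathcal R$ and $a,b\in G\setminus\{1\}$.

As $\K$ is closed under direct products, there is a homomorphism $\pi\colon G\to H\in\K$ with $\pi(a)\ne1$ and $\pi(b)\ne1$. By Theorem \ref{Thm:main}, we can assume that these two elements are conjugate in $H$. Embed $G$ into $E=G\times H$ by $g\mapsto(g,\pi(g))$. The image of $a$ is conjugate to $(a,\pi(b))$, and this element has the same nontrivial projection to $H$ as the image $(b,\pi(b))$ of $b$. By Proposition \ref{Prop:Lift}, $a$ and $b$ are conjugate in an amenable (respectively, elementary amenable) overgroup that is residually $\K$. The subgroup generated by $G$ and a conjugating element belongs to $\mathcal R$.

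Using a diagonal enumeration, we now construct a chain $G=G_0\le G_1\le\cdots$ in $\mathcal R$ such that any two nontrivial elements of any $G_n$ are conjugate in some later term. The union of this chain has exactly two conjugacy classes. It is countable and amenable (respectively, elementary amenable). Each $G_n$ is residually locally indicable and hence locally indicable, so the union is locally indicable too.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:Two}]
Let $A$ be the integral Heisenberg group, and let $\alpha,\beta\in A$ be non-commuting elements. Let $M$ be the group of finite range functions $\ZZ\to A$, on which $\ZZ=\la t\ra$ acts by shifts. Then $M\rtimes\ZZ\in\K$ by Lemma \ref{Lem:Ex}(a). For $Y\subseteq\ZZ$, let $G_Y$ be the subgroup generated by the triple $(t,\iota_{\{0\}}(\alpha),\iota_Y(\beta))$. The elements $t^n\iota_{\{0\}}(\alpha)t^{-n}$ and $\iota_Y(\beta)$ commute if and only if $n\notin Y$. Thus different sets $Y$ give triples satisfying different relations.

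By Theorem \ref{Thm:EmbK}, each $G_Y$ embeds into a countable, locally indicable, elementary amenable group with two conjugacy classes. This group is infinite because $G_Y$ is. A countable group contains only countably many triples, so the groups obtained in this way fall into $2^{\aleph_0}$ isomorphism classes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:Res}]
Let $\mathcal F$ be the class of groups $G$ having a free normal subgroup $R$ with $G/R\in\K$. For such a group, the quotients $G/R^{(n)}$ by the terms of the derived series of $R$ belong to $\K$ by (K1), and $\bigcap_nR^{(n)}=\{1\}$. In particular, $G$ is residually $\K$, and hence torsion-free and residually elementary amenable. The class $\mathcal F$ contains all free groups and all rationally solvable groups, and it is closed under subgroups. It remains to show that it is closed under the operations in the statement.

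Let $G_1,G_2\in\mathcal F$, with corresponding subgroups $R_1$ and $R_2$. The kernel of the map $G_1*G_2\to G_1/R_1\times G_2/R_2$ is free by the Kurosh subgroup theorem, so $G_1*G_2\in\mathcal F$. This covers both operations over the trivial subgroup.

Next, let $\Gamma=\la G,t\mid t^{-1}at=b\ra$, where $G\in\mathcal F$ and $a,b\ne1$. Choose $n$ so that $a,b\notin R^{(n)}$. By Theorem \ref{Thm:main}, $G/R^{(n)}$ has an overgroup $Q\in\K$ in which the images of $a$ and $b$ are conjugate. Hence the map $G\to Q$ extends to $\Gamma$. The kernel of this extension meets each conjugate of $G$ in a conjugate of the free group $R^{(n)}$. It meets each conjugate of $\la a\ra$ trivially, because $Q$ is torsion-free. Thus the kernel acts on the Bass--Serre tree of $\Gamma$ with free vertex stabilizers and trivial edge stabilizers, and so it is free \cite{Se80}. Therefore, $\Gamma\in\mathcal F$.

An amalgamated product $G_1*_{a=b}G_2$ is isomorphic to the subgroup $\la t^{-1}G_1t,G_2\ra$ of $\la G_1*G_2,t\mid t^{-1}at=b\ra$, so it belongs to $\mathcal F$ as well. Finally, $BG(n)$ is obtained from $\la a\ra\cong\ZZ$ by two HNN extensions over cyclic subgroups: the first adds $b$ with $a^b=a^n$, and the second adds $t$ with $a^t=b$.
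\end{proof}

\end{document}
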